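\documentclass[10pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand\N{\mathbb N}
\newcommand\Z{\mathbb Z}
\newcommand\Q{\mathbb Q}
\newcommand\R{\mathbb R}
\newcommand\T{\mathbb T}
\newcommand\E{\mathbb E}
\newcommand\CC{\mathcal C}
\newcommand\PP{\mathcal P}
\newcommand\GG{\mathcal G}
\newcommand\gl{{\rm gl}}
\newcommand\e{{\rm e}}
\newcommand\eps{\varepsilon}
\newcommand\ind{{\bf 1}}
\newcommand\qed{\hfill$\square$\medskip}
\let\hat=\widehat
\let\phi=\varphi

\title{\bf Translation-invariant spaces of continuous functions with an unconditional basis}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
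\maketitle

\noindent{\bf Abstract.} \emph{We prove that the space of continuous functions on the circle with spectrum in $\Lambda$ has an unconditional basis only if $\Lambda$ is a Sidon set, and that the same is true on every compact connected abelian group. For sets of positive integers, the Gordon--Lewis property is already sufficient.}

\section{Introduction}

Let $\Lambda$ be a set of characters of a compact abelian group $G$, and let $\CC_\Lambda$ be its closed linear span in $\CC(G)$. The characters form an unconditional basis of $\CC_\Lambda$ exactly when $\Lambda$ is a \emph{Sidon set}, that is, when $\sum|\hat f(\lambda)|\le S\|f\|_\infty$ for all $f\in\CC_\Lambda$. The least such $S$ is the \emph{Sidon constant} of $\Lambda$. Varopoulos \cite{V} found that this property depends only on the isomorphism class of $\CC_\Lambda$, and Bourgain and Milman \cite{BM} showed that it is equivalent to finite cotype.

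Can $\CC_\Lambda$ have some other unconditional basis when $\Lambda$ is not a Sidon set? On the Cantor group, finite subgroups give easy examples. For the circle, and for connected groups in general, only partial answers seem to be known. Most of them use the Gordon--Lewis property, which is shared by all spaces with an unconditional basis, all Banach lattices and all spaces with local unconditional structure:
\medskip

$(1)$ if $\Lambda$ is a $\Lambda(2)$-set and $\CC_\Lambda$ has the Gordon--Lewis property, then $\Lambda$ is a Sidon set (Pisier \cite{Pi}; see also Kwapie\'n and Pe{\l}czy\'nski \cite{KP});
\smallskip

$(2)$ the disc algebra $\CC_\N$ fails the Gordon--Lewis property (Pe{\l}czy\'nski \cite{Pe});
\smallskip

$(3)$ if $\Lambda$ contains the sum of two infinite sets, then $\CC_\Lambda$ has no unconditional basis (Neuwirth and Ricard \cite{NR}, Theorem 7.4);
\smallskip

$(4)$ the Sidon constant of a set of monomials of degree at most $m$ is bounded by the Gordon--Lewis constant of its span, multiplied by a factor which is exponential in $m$ (see \cite{DGMMM}, Section 6.2, and the references given there).
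\medskip

Each of these statements makes an assumption on the size or the shape of $\Lambda$. Here we settle the question for arbitrary $\Lambda$. If $G$ is connected, then:
\medskip

(A) \emph{if $\CC_\Lambda$ has an unconditional basis, or is merely isomorphic to a complemented subspace of a space with such a basis, then $\Lambda$ is a Sidon set};
\smallskip

(B) \emph{if $\CC_\Lambda$ has the Gordon--Lewis property, then either $\Lambda$ is a Sidon set, or $\Lambda$ has bounded gaps in some two-sided infinite arithmetic progression}.
\medskip

The second case in (B) cannot be omitted, as $\Lambda=\Z$ shows. It never occurs for subsets of $\N$, so the conclusion of $(2)$ holds for every non-Sidon subset of $\N$. Statement (B) comes with a uniform estimate: the Sidon constant of a finite set is bounded by a function of its Gordon--Lewis constant alone, whatever the degree and the number of variables. This function is not explicit.
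\medskip

In Section 2, we draw two inequalities from the Gordon--Lewis property, by the method of \cite{Pi} and \cite{KP}. In Section 3, we deduce that $\Lambda$ is nearly periodic on every long progression. Hence, outside the second case of (B), it has uniformly small density in progressions. In Section 4, we show that $\Lambda$ then contains no large parallelepiped and satisfies a polynomial mesh condition. In Section 5, we improve this condition until (B) follows. Statement (A) is obtained in Section 6 by a gliding hump argument.
\medskip

\noindent{\bf Notation.} From now on $G$ is connected, so that its dual $\Gamma$, written additively, is torsion-free. We write $e_\gamma$ for $\gamma\in\Gamma$ regarded as a function, and $f_t=f(\cdot+t)$. The space of trigonometric polynomials with spectrum in $\Lambda$ is $\PP_\Lambda$, and $\T=\R/\Z$. If $\tilde g(t)=\overline{g(-t)}$, then $g*\tilde g$ has Fourier transform $|\hat g|^2$ and $L^1$-norm at most $\|g\|_1^2$. Arithmetic progressions always have a non-zero step. For $D=(\gamma_1,\dots,\gamma_d)\in\Gamma^d$, we put
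$$[D]=\Big\{\sum_i n_i\gamma_i\,;\ n_i\in\{-1,0,1\}\Big\}.$$

The \emph{Gordon--Lewis constant} $\gl(X)$ is the infimum of the numbers $K$ such that every $1$-summing operator $T\colon X\to\ell_2$ factors as $T=wv$ through a space $L^1(\mu)$, with $\|w\|\,\|v\|\le K\pi_1(T)$. The Gordon--Lewis property means that $\gl(X)<\infty$. It passes to complemented subspaces, with the same constant if the projection has norm $1$ (see \cite{DJT}, Chapter 17). Restricting Fourier series to a coset is a projection of norm $1$. Therefore, for $b\ne0$, the \emph{trace} $\Lambda'=\{j\in\Z\,;\ a+jb\in\Lambda\}$ satisfies $\gl(\CC_{\Lambda'})\le\gl(\CC_\Lambda)$.

A number $K>1$ is fixed throughout Sections 2 to 5. The letters $C,c$ denote positive constants which may depend on $K$, but never on $G$ or $\Lambda$. Any further dependence is shown by a subscript.

\section{Paley constants}

For a finite set $E\subseteq\Lambda$, put
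$$p(E)=\sup\big\{\|\hat g\|_{\ell_2(E)}\,;\ g\in\PP_\Lambda,\ \|g\|_1\le1\big\}\le|E|^{1/2}.$$
This number depends on all of $\Lambda$, and not only on $E$. The next proposition is a localized form of the arguments of \cite{Pi} and \cite{KP}.

\begin{proposition}
Suppose that $\gl(\CC_\Lambda)<K$, and let $E\subseteq\Lambda$ be finite. Then
\begin{equation}\label{one}
\sum_{\lambda\in E}|\hat f(\lambda)|\le K\,p(E)^2\,\|f\|_\infty\qquad\text{for every }f\in\PP_\Lambda.
\end{equation}
If moreover $E\subseteq[D]$ with $D\in\Gamma^d$, then
\begin{equation}\label{two}
|E|\le C\,d\log(2d)\,p(E)^2.
\end{equation}
\end{proposition}

\noindent{\bf Proof.} Let $p=p(E)$. The map $T\colon f\mapsto\hat f_{|E}$, from $\CC_\Lambda$ to $\ell_2(E)$, satisfies $\|Tf\|\le p\|f\|_1$, so $\pi_1(T)\le p$. Write $T=wv$ through $L^1(\mu)$, with $\|v\|\le Kp$ and $\|w\|\le1$, and put $V_\lambda=ve_\lambda$. Only finitely many of these functions are used at a time, so we may suppose that $\mu$ is $\sigma$-finite. Then $(wh)_\lambda=\int hW_\lambda\,d\mu$, where $\sum_{\lambda\in E}|W_\lambda|^2\le1$ almost everywhere, and $\int V_\lambda W_\lambda\,d\mu=1$ for $\lambda\in E$. Hence, for all scalars $a_\lambda$,
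\begin{equation}\label{square}
\sum_{\lambda\in E}|a_\lambda|\le\int\Big(\sum_{\lambda\in E}|a_\lambda V_\lambda|^2\Big)^{1/2}d\mu.
\end{equation}

For $f\in\PP_\Lambda$, let $g_\omega=\sum_{\lambda\in\Lambda}\hat f(\lambda)V_\lambda(\omega)e_\lambda$. As $g_\omega(t)=(vf_t)(\omega)$, inequality \eqref{square} gives
$$\sum_{\lambda\in E}|\hat f(\lambda)|\le p\int\|g_\omega\|_1\,d\mu(\omega)=p\int_G\|vf_t\|\,dt\le Kp^2\|f\|_\infty.$$

Next, take $a_\lambda=1$ in \eqref{square}. By Khintchine's inequality, with random signs $\eps_\lambda$,
$$|E|\le Cp\ \E\Big\|\sum_{\lambda\in E}\eps_\lambda e_\lambda\Big\|_\infty.$$
Each $e_\lambda$ is a monomial in $d$ unimodular functions, with exponents in $\{-1,0,1\}$. For such monomials, the Kahane--Salem--Zygmund inequality (\cite{Ka}, Chapter 6) bounds the expectation by $C(|E|\,d\log 2d)^{1/2}$. This proves \eqref{two}.\qed

Let $\Pi_J$ be the set of non-zero $n\in\{-1,0,1\}^J$ whose first non-zero coordinate is $1$. We write $n\cdot z=\sum_j n_jz_j$.

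\begin{definition}
A subset $A$ of an abelian group is \emph{one-sided at $x$ along} $z=(z_1,\dots,z_J)$ if
$$x+n\cdot z\in A\quad\text{and}\quad x-n\cdot z\notin A\qquad\text{for every }n\in\Pi_J.$$
\end{definition}

The following is a finite version of Pe{\l}czy\'nski's theorem on the disc algebra.

\begin{proposition}\label{sided}
There is an integer $J=J(K)$ such that, if $\gl(\CC_\Lambda)<K$, then $\Lambda$ is not one-sided at any $x\in\Gamma$ along any $z\in\Gamma^J$.
\end{proposition}

\noindent{\bf Proof.} Suppose that $\Lambda$ is one-sided at $x$ along $z$. Then $n\cdot z\ne0$ for $n\in\Pi_J$, so the $z_j$ are distinct. Let $E=\{x+z_1,\dots,x+z_J\}$. For $g\in\PP_\Lambda$ and $|w|=1$, put
\begin{align*}
h(w)&=\int_G g\,\overline{e_x}\,\prod_{j=1}^J\big(1+{\rm Re}\,(w^{3^{J-j}}\overline{e_{z_j}})\big)\,dt\\
&=\sum_{n\in\{-1,0,1\}^J}2^{-\sum|n_j|}\,\hat g(x+n\cdot z)\,w^{\sum n_j3^{J-j}}.
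\end{align*}
The Riesz product is non-negative and has mean $1$ in $w$, so $\|h\|_1\le\|g\|_1$. The exponents are distinct, and the negative ones correspond to $n\in-\Pi_J$. Thus $h$ is analytic, and Paley's inequality $\sum_k|\hat h(3^k)|^2\le C\|h\|_1^2$ (\cite{Ru}, Section 8.6) gives $p(E)\le C$.

We now use Fournier's variant \cite{F} of the Rudin--Shapiro construction. With $a=J^{-1/2}$ and $|\zeta_j|=1$, let $\Phi(\zeta)$ be the upper right entry of
$$\begin{pmatrix}1&a\zeta_1\\-a\overline{\zeta_1}&1\end{pmatrix}\cdots
\begin{pmatrix}1&a\zeta_J\\-a\overline{\zeta_J}&1\end{pmatrix}.$$
Each factor has norm $(1+a^2)^{1/2}$, so $|\Phi|\le\sqrt\e$. The spectrum of $\Phi$ lies in $\Pi_J$, and the coefficient of each $\zeta_j$ is $a$. Hence $f^\zeta=e_x\Phi(\zeta_1e_{z_1},\dots,\zeta_Je_{z_J})$ belongs to $\PP_\Lambda$, and the mean in $\zeta$ of $\overline{\zeta_j}\,\hat{f^\zeta}(x+z_j)$ is $a$. Applying \eqref{one} to $f^\zeta$ and averaging, we get $\sqrt J\le C$.\qed

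\section{Arithmetic progressions}

\begin{theorem}\label{periodic}
For every $\eps>0$ there are integers $q\ge2$ and $L$, depending only on $K$ and $\eps$, with the following property. If $\Lambda\subseteq\Z$ and $\gl(\CC_\Lambda)<K$, then for every interval $I$ of at least $L$ integers there is a $q$-periodic set $R$ such that $|(\Lambda\triangle R)\cap I|\le\eps|I|$.
\end{theorem}

We need a fact about measurable subsets of the line.

\begin{lemma}\label{line}
Let $A\subseteq\R$ be measurable, and let $I$ be a bounded open interval with $0<|A\cap I|<|I|$. For all $J\ge1$ and $r>0$, there are rationals $z_1,\dots,z_J\in(-r,r)$ such that $A$ is one-sided along $z$ at every point of a subset of $I$ of positive measure.
\end{lemma}

\noindent{\bf Proof.} Let $S$ be the set of points of $I$ having no neighbourhood on which $\ind_A$ is almost everywhere constant. It is non-empty and closed in $I$. Let $S_l$ be the set of $x\in S$ such that $\ind_A(x+t)=\ind_A(x-t)$ for almost all $|t|<1/l$. It is closed in $S$, because translation is continuous in $L^1_{\rm loc}$.

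Suppose that $S=\bigcup_lS_l$. By Baire's theorem, some $S_l$ is a neighbourhood in $S$ of some $x\in S$. If $x$ is isolated in $S$, then $\ind_A$ is constant on each side of $x$, and the two constants agree. Otherwise there are $x_i\ne x$ in $S_l$ tending to $x$. Composing the reflections in $x$ and $x_i$, we see that $\ind_A$ has the arbitrarily small periods $2(x_i-x)$ on a fixed neighbourhood of $x$, so it is constant there. Both cases contradict $x\in S$.

There is therefore an $x\in I$ such that $\{t\,;\ x+t\in A,\ x-t\notin A\}$ has positive measure in every neighbourhood of $0$. Put $r_1=r$. Given $r_j$, continuity of translation provides $0<r_{j+1}<r_j$ with the following property. Whenever $t,z_{j+1},\dots,z_J$ have modulus less than $r_{j+1}$, we have $x+t\in I$, and the set of $z_j\in(-r_j,r_j)$ such that
$$x+t+y\in A,\quad x+t-y\notin A\qquad\text{for all }y\in z_j+[z_{j+1},\dots,z_J]$$
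has positive measure. Integrating successively in $z_1,\dots,z_J,t$, we find that the pairs $(x',z)\in I\times(-r,r)^J$ such that $A$ is one-sided at $x'$ along $z$ form a set of positive measure. The measure of its section over $z$ depends continuously on $z$, so it is positive for some rational $z$.\qed

\noindent{\bf Proof of Theorem~\ref{periodic}.} If the theorem fails for some $\eps$, it fails for $q=k!$ and $L=k\cdot k!$, for every $k\ge2$. Translate the offending interval and remove fewer than $k!$ of its points. For large $k$, we obtain a set $\Lambda_k$ with $\gl(\CC_{\Lambda_k})<K$ and a positive multiple $N_k$ of $k!$, such that $\Lambda_k$ differs from every $k!$-periodic set in at least $\eps N_k/2$ points of $I_k=\{0,\dots,N_k-1\}$. We identify $I_k$ with $Z_k=\Z/N_k\Z$, endowed with the uniform probability, and let $f_k$ be the indicator function of $\Lambda_k\cap I_k$.
\smallskip

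1) \emph{Passage to a limit.} This step is a standard construction (compare \cite{Sz}). List the elements $\xi_{k,1},\dots,\xi_{k,N_k}$ of $Z_k$ in order of decreasing $|\hat f_k|$. Put $\xi_{k,0}=1$, and $\xi_{k,i}=0$ for $i>N_k$. Define
$$\pi_k\colon Z_k\to\Omega=\T^{\{0,1,2,\dots\}},\qquad\pi_k(x)=(\xi_{k,i}\,x/N_k)_{i\ge0}.$$
For $y\in\Omega$, we write $|y|_0$ for the distance from the coordinate $y_0$ to $0$ in $\T$.

After passing to a subsequence, for each character $\chi$ of $\Omega$, the character $\chi\circ\pi_k$ is either eventually trivial or eventually non-trivial. Let $H\subseteq\Omega$ be the annihilator of the group of characters of the first kind. The images under $\pi_k$ of the uniform probabilities converge weak$^*$ to the Haar measure of $H$. Every cluster point of a sequence $(\pi_k(x_k))$ lies in $H$, and every point of $H$ is the limit of such a sequence. After another extraction, there is a Borel function $F\colon H\to[0,1]$ such that
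$$\E\big(f_k\cdot(\phi\circ\pi_k)\big)\longrightarrow\int_HF\phi\qquad\text{for every }\phi\in\CC(\Omega).$$
For every $\phi\in\CC(\Omega)$, we then have
\begin{equation}\label{unif}
\limsup_k\big\|(f_k-\phi\circ\pi_k)^\wedge\big\|_\infty\le\|F-\phi\|_{L^1(H)}.
\end{equation}
To see this, we may assume that $\phi$ is a trigonometric polynomial. Consider characters $\chi_k$ of $Z_k$ which attain the upper limit along a subsequence. If $\chi_k=\chi\circ\pi_k$ infinitely often for a fixed $\chi$, the corresponding coefficients tend to $\int_H(F-\phi)\overline\chi$. Otherwise, the coefficient of $\phi\circ\pi_k$ at $\chi_k$ is eventually $0$. In that case, for each $i$, Parseval's identity also gives $|\hat f_k(\chi_k)|\le i^{-1/2}$ eventually.
\smallskip

2) \emph{$F$ is an indicator function.} Fix an integer $m\ge1$ and $0<\eta<1/2$. Choose a closed neighbourhood $V$ of $0$ in $\Omega$ on which $|u|_0\le\eta/2m$, and such that $\|F_u-F\|_1\le\eta$ whenever $u\in H$ is a sum of $2m$ elements of $V$. There is a $\beta>0$ such that $B_k=\pi_k^{-1}(V)$ has density at least $\beta$ for large $k$. Let $0<\delta<\eta$, and take a continuous $\phi\colon\Omega\to[0,1]$ with $\|F-\phi\|_{L^1(H)}\le\delta$. Put $s_k=\phi\circ\pi_k$ and $h=f_k-s_k$.

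Choose $x\in Z_k$ and $z_1,\dots,z_{2m}\in B_k$ uniformly and independently. For $\omega\in\{0,1\}^{2m}$, let $x_\omega=x+\omega\cdot z$. Put
$$W=\sup_{|\zeta_i|=1}\big|\E_\omega\big(f_k(x_\omega)-s_k(x)\big)\zeta^\omega\big|,\qquad
W'=\sup_{|\zeta_i|=1}\big|\E_\omega h(x_\omega)\zeta^\omega\big|.$$
Then $W\le W'+\E_\omega|s_k(x_\omega)-s_k(x)|$. By the choice of $V$ and the uniform continuity of $\phi$, the expectation of the last term has upper limit at most $\eta+2\delta$ as $k\to\infty$.

To estimate $W'$, split $\omega$ into two halves and use the Cauchy--Schwarz inequality twice:
$$W'^{\,4}\le\E_{\sigma,\sigma',\tau,\tau'\in\{0,1\}^m}\ h(x_{\sigma\tau})h(x_{\sigma'\tau})h(x_{\sigma\tau'})h(x_{\sigma'\tau'}).$$
The terms with $\sigma=\sigma'$ or $\tau=\tau'$ contribute at most $2^{1-m}$. Any other term has expectation
$$\E_{x,s,t\in Z_k}\ \rho(s)\rho'(t)\,h(x)h(x+s)h(x+t)h(x+s+t),$$
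where $\rho,\rho'$ are probability densities bounded by $1/\beta$. Its modulus is at most
$$\frac1\beta\sum_\xi|\hat{\rho'}(\xi)|\ \E_s|\hat{hh_s}(\xi)|^2
=\frac1\beta\sum_\xi|\hat{\rho'}(\xi)|\,\big(|\hat h|^2*|\hat h|^2\big)(\xi)\le\beta^{-3/2}\|\hat h\|_\infty.$$
The last inequality uses $\|\hat{\rho'}\|_2\le\beta^{-1/2}$, $\|\hat h\|_2\le1$ and Young's inequality. With \eqref{unif}, this gives
\begin{equation}\label{W}
\limsup_k\E W\le3\eta+\big(2^{1-m}+\beta^{-3/2}\delta\big)^{1/4}.
\end{equation}

Represent $x$ in $I_k$, and each $z_i$ by an integer of least modulus. Outside an event of probability $2\eta+o(1)$, the $4^m$ integers $x_\omega$ are distinct and lie in $I_k$. In that case, let $E$ be the set of those which belong to $\Lambda_k$, and let $a=s_k(x)$. Taking $\zeta_i=1$, we get $\big|4^{-m}|E|-a\big|\le W$. If $g\in\PP_{\Lambda_k}$ and $\|g\|_1\le1$, integration against $g*\tilde g$ gives
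$$(1-a)\,4^{-m}\sum_{\lambda\in E}|\hat g(\lambda)|^2=\E_\omega\big(f_k(x_\omega)-a\big)|\hat g(x_\omega)|^2\le W.$$
Since $E\subseteq[x,z_1,\dots,z_{2m}]$, inequality \eqref{two} yields $(1-a)4^{-m}|E|\le Cm^2W$. Hence $a(1-a)\le Cm^2W$, and so
$$\int_H\phi(1-\phi)\le2\eta+Cm^2\limsup_k\E W.$$
Use \eqref{W}, and let successively $\delta\to0$, $\eta\to0$ and $m\to\infty$. We obtain $\int_HF(1-F)=0$, that is, $F=\ind_A$ for a Borel set $A\subseteq H$.

Since $|f-s|=f+s-2fs$ for $f\in\{0,1\}$ and $s\in[0,1]$, it follows that
\begin{equation}\label{strong}
\E|f_k-\phi\circ\pi_k|\longrightarrow\int_H|\ind_A-\phi|\qquad\text{for every continuous }\phi\colon\Omega\to[0,1].
\end{equation}

3) \emph{One-sided points of $A$.} Let $J=J(K)$ be as in Proposition~\ref{sided}. For $u_1,\dots,u_J\in H$, let $Y=Y(u_1,\dots,u_J)$ be the set of $y\in H$ such that $|y|_0>\sum_j|u_j|_0$ and $A$ is one-sided at $y$ along $(u_j)$. We claim that $Y$ is a null set.

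If it is not, take a continuous $w\ge0$ on $\Omega$, with compact support in $\{|y|_0>\sum_j|u_j|_0\}$, such that $\int_Yw>0$. Choose $z^k\in Z_k^J$ with $\pi_k(z^k_j)\to u_j$. Approximating $\ind_A$ by continuous functions and using \eqref{strong}, we get
$$\E_x\ w(\pi_k(x))\prod_{n\in\Pi_J}f_k(x+n\cdot z^k)\big(1-f_k(x-n\cdot z^k)\big)\longrightarrow\int_Yw>0.$$
For large $k$, some $x\in I_k$ therefore gives a non-zero term. Represent the $z^k_j$ by integers of least modulus. The condition on the support of $w$ ensures that all the integers $x\pm n\cdot z^k$ lie in $I_k$. Thus $\Lambda_k$ is one-sided at $x$ along $z^k$, contrary to Proposition~\ref{sided}.
\smallskip

4) \emph{The spectrum of $F$ consists of torsion elements.} A homomorphism $\theta\colon\hat H\to\R$ defines a continuous homomorphism $u\colon\R\to H$ by $\chi(u(t))=\e^{2\pi it\theta(\chi)}$. For $y\in H$, put
$$A_y=\{t\in\R\,;\ y+u(t)\in A\},\qquad O_y=\{t\in\R\,;\ |y+u(t)|_0>0\}.$$
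By Step 3 and Fubini's theorem, for almost every $y$ and almost every $t$, the point $y+u(t)$ lies in none of the sets $Y(u(z_1),\dots,u(z_J))$ with $z\in\Q^J$. Apply Lemma~\ref{line}, with $r$ small, to intervals which are relatively compact in $O_y$. It shows that, for almost every $y$,
\begin{equation}\label{const}
\ind_{A_y}\text{ is almost everywhere constant on each component of }O_y.
\end{equation}

Let $\chi_0\in\hat H$ be the character given by the coordinate $y_0$. It has infinite order, so $y_0\ne0$ almost everywhere. Let $\chi\in\hat H$ have infinite order. If $\chi$ and $\chi_0$ are rationally independent, choose $\theta$ with $\theta(\chi)=1$ and $\theta(\chi_0)=0$. Then $O_y=\R$ for almost every $y$. By \eqref{const}, $F$ is invariant under $u(\R)$, and so $\hat F(\chi)=0$.

Otherwise $a\chi=b\chi_0$ for some non-zero integers $a,b$. Extend $\chi$ to $\Omega$. For large $k$, the frequency $\xi_k$ of $\chi\circ\pi_k$ satisfies $a\xi_k\equiv b\pmod{N_k}$, and $a$ divides $N_k$. Hence $a$ divides $b$. Choose now $\theta$ with $\theta(\chi_0)=1$. What we have just proved shows that $\theta$ takes integer values on the whole spectrum of $F$. Thus $\ind_{A_y}$ has period $1$ for almost every $y$. The components of $O_y$ are consecutive intervals of length $1$, so \eqref{const} again shows that $F$ is invariant under $u(\R)$. As $\theta(\chi)=b/a\ne0$, we get $\hat F(\chi)=0$.
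\smallskip

5) \emph{Conclusion.} By Step 4, there is a trigonometric polynomial $\psi$ on $\Omega$, whose characters have finite order on $H$, with $\|F-\psi\|^2_{L^2(H)}<\eps/8$. For large $k$, the function $\psi\circ\pi_k$ is $k!$-periodic. Expanding the square and using $f_k^2=f_k$ and $F^2=F$, we also have $\E|f_k-\psi\circ\pi_k|^2<\eps/8$ for large $k$. The $k!$-periodic set $\{{\rm Re}\,\psi\circ\pi_k>1/2\}$ then differs from $\Lambda_k$ in fewer than $\eps N_k/2$ points of $I_k$, a contradiction.\qed

\begin{definition}
A set $\Lambda\subseteq\Gamma$ is \emph{nowhere syndetic} if each of its traces $\{j\in\Z\,;\ a+jb\in\Lambda\}$, $b\ne0$, misses arbitrarily long intervals. We denote by $\GG_K$ the class of nowhere syndetic subsets $\Lambda$ of torsion-free abelian groups such that $\gl(\CC_\Lambda)<K$.
\end{definition}

Replacing $\Gamma$ by $\Gamma\otimes\Q$ does not change the norms of polynomials. It also preserves the property just defined, since an infinite progression of $\Gamma\otimes\Q$ meets $\Gamma$ in at most one point or in an infinite progression. \emph{We may therefore assume, in the study of $\GG_K$, that $\Gamma$ is a vector space over $\Q$.}

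\begin{corollary}\label{thin}
For every $\eps>0$ there is a $B=B(K,\eps)$ such that $|\Lambda\cap P|\le\eps|P|$ for every $\Lambda\in\GG_K$ and every finite progression $P$ with at least $B$ terms.
\end{corollary}

\noindent{\bf Proof.} By passing to traces, we can use Theorem~\ref{periodic} on any progression. Let $(q,L_1)$ correspond to the error $1/100$, and $(q',L_2)$ to the error $1/(200q)$. Put $L=\max(L_1,L_2,200q')$ and $\delta(P)=|\Lambda\cap P|/|P|$. If $P'\subseteq P$ have the same step and $L\le|P'|\le|P|\le qL$, then
\begin{equation}\label{near}
|\delta(P)-\delta(P')|\le1/50.
\end{equation}
Indeed, both numbers are within $1/100$ of the density of the $q'$-periodic set which approximates $\Lambda$ on $P$.

Call $P$ \emph{mixed} if it contains two progressions $P_0,P_1$, with the same step as $P$ and at least $L$ terms, such that $\delta(P_0)\le1/3$ and $\delta(P_1)\ge2/3$. Suppose that mixed progressions exist, and take one with $|P|$ minimal. By \eqref{near}, $|P|>qL$. Enlarge $P_0$ and $P_1$ inside $P$, if necessary, until they have $qL$ terms. By \eqref{near} again, we then have $\delta(P_0)\le0.36$ and $\delta(P_1)\ge0.64$.

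Split $P$ into its $q$ classes modulo $q$. Each class meets $P_1$ in at least $L$ points, and this number is within one per cent of $|P_1|/q$. The $q$-periodic set which approximates $\Lambda$ on $P_1$ thus consists of at least $0.62q$ classes. On all but at most $0.04q$ of these, $\Lambda$ has density at least $2/3$ in $P_1$. In the same way, $\Lambda$ has density at most $1/3$ in $P_0$ on more than half of the classes. Some class has both properties. It is mixed and shorter than $P$, a contradiction.

So there is no mixed progression. Since $\Lambda$ is nowhere syndetic, this forces $\delta(P)<2/3$ whenever $|P|\ge L$. Finally, apply Theorem~\ref{periodic} with the error $\eps/2$, to a progression $P$ so long that each class has at least $L$ terms. On each class, whether it lies in $R$ or not, $\Lambda$ has at most twice as many points as $\Lambda\triangle R$. Hence $|\Lambda\cap P|\le\eps|P|$.\qed

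\section{Parallelepipeds}

Write $z_A=\sum_{i\in A}z_i$. A \emph{parallelepiped of dimension $m$} is a set of the form $\{x+z_A\,;\ A\subseteq\{1,\dots,m\}\}$ with exactly $2^m$ elements.

\begin{theorem}\label{cubes}
There is an $m_0=m_0(K)$ such that no $\Lambda\in\GG_K$ contains a parallelepiped of dimension $m_0$.
\end{theorem}

For non-empty finite sets of integers, $A<A'$ means $\max A<\min A'$. We use the finite form of the Milliken--Taylor theorem (\cite{Mi}, \cite{Ta}). Given $k$, $m$ and a number of colours, there is an $m_0$ with the following property. For every colouring of the $k$-tuples $A_1<\dots<A_k$ of subsets of $\{1,\dots,m_0\}$, there are sets $D_1<\dots<D_m$ such that all the $k$-tuples whose members are unions of some of the $D_i$ have the same colour.
\medskip

\noindent{\bf Proof.} Let $B=B(K,1/30)$ be given by Corollary~\ref{thin}. Let $m=7\ell$, where the large integer $\ell$ depends only on $K$. Suppose that $\Lambda$ contains a parallelepiped of dimension $m_0$, where $m_0$ is large in terms of $B$ and $m$. Give to $A_0<\dots<A_6$, as its colour, the set of $(j_1,j_3,j_5)\in\{0,\dots,B\}^3$ for which
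\begin{equation}\label{word}
x+z_{A_0}+j_1z_{A_1}+z_{A_2}+j_3z_{A_3}+z_{A_4}+j_5z_{A_5}+z_{A_6}
\end{equation}
belongs to $\Lambda$. Replacing the edges by the $z_{D_i}$, we obtain a parallelepiped $E\subseteq\Lambda$, with edges again called $z_1,\dots,z_m$, for which this colour is a fixed set $\Sigma$.

Consider a word in $\{0,1,*\}^3$ with at least one star. When the stars are replaced by $j=1,\dots,B$, the point \eqref{word} runs through a progression with non-zero step. So at most $B/30$ values of $j$ give an element of $\Sigma$. There are fewer than $27$ words. We can therefore fix $j\in\{1,\dots,B\}$ such that no word gives an element of $\Sigma$.

By \eqref{two}, there is an $h=g*\tilde g\in\PP_\Lambda$ with $\|h\|_1\le1$ and
$$\E_A\,\hat h(x+z_A)\ge\frac c{\ell\log\ell},$$
the mean being over all subsets $A$ of $\{1,\dots,m\}$. Cut $\{1,\dots,m\}$ into consecutive intervals $T_0,\dots,T_6$ of length $\ell$. Let $\zeta_i=\overline{e_{z_i}}$. For $I=\{i_1,i_3,i_5\}$ with $i_s\in T_s$, put
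$$\Theta_I=\int_Gh\,\overline{e_x}\ \prod_{i\in I}\Big(\frac{1+\zeta_i}2-\zeta_i^{\,j}\Big)\prod_{i\notin I}\frac{1+\zeta_i}2\ dt.$$

Expand the first product. One term is $\E_A\hat h(x+z_A)$. Each of the seven others is, up to sign, a mean of $\hat h(x+\sum n_iz_i)$, where $n_i=j$ on a non-empty subset of $I$ and the other $n_i$ are independent and uniform in $\{0,1\}$. Suppose that each of $T_0,T_2,T_4,T_6$ contains an index with $n_i=1$. Then the point $x+\sum n_iz_i$ has the form \eqref{word}, with $A_s=\{i_s\}$ for odd $s$, and it lies outside $\Lambda$ by the choice of $j$. The opposite event has probability at most $4\cdot2^{-\ell}$. Hence
$$|\Theta_I|\ge\frac c{\ell\log\ell}-28\cdot2^{-\ell}.$$

For an upper bound, fix a point of $G$, and put $t_i=|1-\zeta_i|\le2$ and $\tau=(\sum_it_i^2)^{1/2}$. We have
$$\Big|\frac{1+\zeta_i}2-\zeta_i^{\,j}\Big|\le2Bt_i,\qquad\Big|\frac{1+\zeta_i}2\Big|=\Big(1-\frac{t_i^2}4\Big)^{1/2}\le\e^{-t_i^2/8}.$$
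The mean of $t_i$ over any $T_s$ is at most $\tau/\sqrt\ell$. Averaging over $I$, we get
$$\E_I|\Theta_I|\le(2B)^3\,\e^{3/2}\,\ell^{-3/2}\,\sup_{\tau\ge0}\tau^3\e^{-\tau^2/8}\le C\ell^{-3/2}.$$
The two estimates are incompatible when $\ell$ is large.\qed

\begin{corollary}\label{mesh}
There are constants $C$ and $\alpha$, depending only on $K$, such that $|\Lambda\cap[D]|\le Cd^\alpha$ for all $\Lambda\in\GG_K$, $d\ge1$ and $D\in\Gamma^d$.
\end{corollary}

The proof uses two lemmas. For $D=(\gamma_1,\dots,\gamma_d)$ and an integer $L\ge1$, put $Q(L)=\{\sum n_i\gamma_i\,;\ n_i\in\Z,\ |n_i|\le L\}$. By binary expansion, $Q(L)\subseteq[D']$ for a family $D'$ of length at most $d(1+\log_2L)$.

\begin{lemma}\label{window}
If $E\subseteq\Lambda\cap Q(L)$, there is a polynomial $g$ with spectrum in $\Lambda\cap Q(2dL)$ such that $\|g\|_1\le1$ and $\|\hat g\|_{\ell_2(E)}\ge p(E)/3$.
\end{lemma}

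\noindent{\bf Proof.} Let $Q=Q(dL)$. If $\gamma_i\ne0$, then $Q$ is a union of progressions with step $\gamma_i$ and $2dL+1$ terms, so $|(Q\pm\gamma_i)\setminus Q|\le|Q|/(2dL+1)$. Hence $|(Q+\gamma)\setminus Q|\le|Q|/2$ for $\gamma\in Q(L)$. The kernel $|Q|^{-1}|\sum_{\gamma\in Q}e_\gamma|^2$ therefore has $L^1$-norm $1$, spectrum in $Q(2dL)$, and coefficients at least $1/2$ on $Q(L)$. Convolve it with a polynomial which nearly attains $p(E)$.\qed

Let $\mathcal E(F)$ be the number of solutions of $\lambda_1+\lambda_2=\lambda_3+\lambda_4$ in a finite set $F$.

\begin{lemma}\label{energy}
There is a $\theta=\theta(K)\in(0,1)$ such that $\mathcal E(F)\le C|F|^{3\theta}$ for every finite subset $F$ of a set $\Lambda\in\GG_K$.
\end{lemma}

\noindent{\bf Proof.} Write $N=|F|$ and $\mathcal E(F)=N^3/\kappa$. The Balog--Szemer\'edi--Gowers theorem (\cite{TV}, Section 2.5) gives $F_0\subseteq F$ with $|F_0|\ge N/M$ and $|F_0-F_0|\le MN$, where $M=(2\kappa)^C$. We now argue as in Szemer\'edi's cube lemma. Suppose that $z_1,\dots,z_i$ and $F_i\subseteq F_0$ have been chosen, and that $|F_i|\ge2\cdot3^i$. At least half of the pairs in $F_i\times F_i$ have their difference outside $[z_1,\dots,z_i]$. So there is a $z_{i+1}\notin[z_1,\dots,z_i]$ such that $F_{i+1}=F_i\cap(F_i-z_{i+1})$ has at least $|F_i|^2/(2MN)$ elements. By induction, $|F_i|\ge2MN(2M^2)^{-2^i}$.

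By Theorem~\ref{cubes}, the construction stops at some $i<m_0$. Hence $N\le3^{m_0}(2M^2)^{2^{m_0}}$, which means that $\kappa\ge cN^c$.\qed

\noindent{\bf Proof of Corollary~\ref{mesh}.} Let $E_j=\Lambda\cap Q((2d)^j)$ and $n_j=|E_j|$. We may assume that $n_0\ge1$. The set $E_j$ lies in some $[D']$ with $D'$ of length at most $(j+1)d^2$. By \eqref{two} and Lemma~\ref{window}, there is a $g\in\PP_{E_{j+1}}$ with $\|g\|_1\le1$ and $n_j\le C(j+1)^2d^4\|g\|_2^2$. H\"older's inequality gives
\begin{equation}\label{holder}
\|g\|_2^6\le\|g\|_1^2\,\|g\|_4^4,
\end{equation}
and $\|g\|_4^4\le\mathcal E(E_{j+1})$ because $|\hat g|\le1$. By Lemma~\ref{energy},
$$n_j\le C(j+1)^2d^4\,n_{j+1}^{\theta}.$$
For fixed $d$ we have $\log n_j=O(j)$, so $\theta^j\log n_j\to0$. Iteration gives
$$\log n_0\le\sum_{j\ge0}\theta^j\log\big(C(j+1)^2d^4\big).$$
This is the assertion, with $\alpha=4/(1-\theta)$.\qed

\section{The Gordon--Lewis property}

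\begin{theorem}\label{main}
For every $K$ there is an $S(K)<\infty$ with the following property. If $G$ is a compact connected abelian group, $\Lambda\subseteq\Gamma$ is nowhere syndetic and $\gl(\CC_\Lambda)<K$, then $\Lambda$ is a Sidon set with constant at most $S(K)$.
\end{theorem}

Finite sets are nowhere syndetic, and so are the sets in the first corollary below. Since $\CC_\Lambda\simeq\ell_1(\Lambda)$ for a Sidon set, both corollaries are immediate.

\begin{corollary}
Let $\Lambda$ be a subset of $\N^d$, or a subset of $\Z$ with arbitrarily long gaps. The following are equivalent: $\Lambda$ is a Sidon set; $\CC_\Lambda$ is isomorphic to a Banach lattice; $\CC_\Lambda$ has local unconditional structure; $\CC_\Lambda$ has the Gordon--Lewis property.
\end{corollary}

\begin{corollary}
Let $\Lambda_n\subseteq\Z^{d_n}$ be arbitrary finite sets. Their Sidon constants are bounded if and only if the numbers $\gl(\CC_{\Lambda_n})$ are bounded.
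\end{corollary}

In the rest of this section, $\Lambda\in\GG_K$ is non-empty. Put
$$p_n=\sup\{p(E)\,;\ E\subseteq\Lambda,\ |E|\le n\},\qquad\text{so that }1\le p_n\le\sqrt n.$$
By \eqref{one}, it suffices to bound $p_n$. Apply Lemma~\ref{window} with $L=1$ and with $D$ a list of the elements of $E$, and then Corollary~\ref{mesh}. We obtain an integer $b=b(K)\ge1$ such that, for $n\ge2$ and $E\subseteq\Lambda$ with $|E|\le n$, there is a $g\in\PP_\Lambda$ with
\begin{equation}\label{local}
\|g\|_1\le1,\qquad\|\hat g\|_{\ell_2(E)}\ge p(E)/3,\qquad|{\rm supp}\,\hat g|\le n^b.
\end{equation}

\begin{lemma}\label{linear}
For every $\eps>0$, we have $p_n\le C_\eps n^\eps$, and $|\Lambda\cap[D]|\le C_\eps d^{1+\eps}$ for all $D\in\Gamma^d$.
\end{lemma}

\noindent{\bf Proof.} Suppose that $\alpha>1$ and that $|\Lambda\cap[D]|\le C_\alpha d^\alpha$ holds throughout $\GG_K$. We shall show that
\begin{equation}\label{pn}
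p_n^2\le C_\alpha(\log n)^2\,n^{(\alpha-1)/(\alpha+1)}\qquad(n\ge2).
\end{equation}
If $n=|\Lambda\cap[D]|\ge2$, then \eqref{two} and \eqref{pn} give $n^{2/(\alpha+1)}\le C_\alpha d\log(2d)(\log n)^2$. So the mesh condition holds with every exponent larger than $(\alpha+1)/2$. Starting from Corollary~\ref{mesh} and iterating, we reach every exponent larger than $1$, and both assertions follow.

To prove \eqref{pn}, we sample the large spectrum at random, as Bateman and Katz \cite{BK} and Bloom \cite{Bl} do. Take $g$ as in \eqref{local}, so that $\|g\|_\infty\le n^b$. Let $0<\delta\le1$, and suppose that $F=\{|\hat g|\ge\delta\}$ has $N\ge1$ elements. Put $k=\lceil b\log n\rceil$ and $s=\lceil2\e k/\delta\rceil$. For a suitable $\phi\in\PP_F$ with unimodular coefficients,
$$(\delta N)^{2k}\le\Big(\int|\phi|\,|g|\Big)^{2k}\le\int|\phi|^{2k}|g|\le n^b\|\phi\|_{2k}^{2k}.$$
Let $x_1,\dots,x_s$ be independent and uniform in $F$. By the last inequality, the event $x_1+\dots+x_k=x_{k+1}+\dots+x_{2k}$ has probability at least $\delta^{2k}n^{-b}$. The number $R$ of $\nu\in\{-1,0,1\}^s$ with $\sum\nu_ix_i=0$ therefore satisfies
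$$\E R\ge\binom s{2k}\delta^{2k}n^{-b}\ge\e^{2k}n^{-b}\ge\e.$$

Call an index $i$ \emph{dependent} if $x_i$ or $2x_i$ belongs to $[x_1,x_1,\dots,x_{i-1},x_{i-1}]$. The last index at which two distinct relations $\nu$ differ is dependent. Hence $R\le3^X$, where $X$ is the number of dependent indices. Apply the mesh condition to the family above and to its half, which exists since $\Gamma$ is a $\Q$-vector space. It shows that, given $x_1,\dots,x_{i-1}$, the index $i$ is dependent with probability at most $C_\alpha s^\alpha/N$. Thus
$$\E R\le(1+2C_\alpha s^\alpha/N)^s\le\exp(2C_\alpha s^{\alpha+1}/N).$$
Comparing the two bounds, we get $N\le C_\alpha(\delta^{-1}\log n)^{\alpha+1}$. In other words, the $j$-th largest of the numbers $|\hat g(\lambda)|$ is at most $C_\alpha j^{-1/(\alpha+1)}\log n$. Summing the squares for $j\le n$ gives \eqref{pn}.\qed

By \eqref{one}, a subset of $\Lambda$ with at most $n$ elements has Sidon constant at most $Kp_n^2$. Rudin's inequality (\cite{Ru}, Section 5.7) states that $\|\phi\|_r\le CS\sqrt r\,\|\phi\|_2$ for $r\ge2$, when the spectrum of $\phi$ has Sidon constant $S$. Splitting the spectrum in two, we obtain, for $F\subseteq\Lambda\cup(-\Lambda)$ with $|F|\le n$,
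\begin{equation}\label{rudin}
\|\phi\|_r\le Cp_n^2\sqrt r\,\|\phi\|_2\qquad(\phi\in\PP_F,\ r\ge2).
\end{equation}
For $r=4$, the power of $p_n$ can be made arbitrarily small.

\begin{lemma}\label{four}
Let $F\subseteq\Lambda\cup(-\Lambda)$ be symmetric, with $|F|\le n$. Then, for all $\eps>0$ and $\phi\in\PP_F$,
$$\|\phi\|_4^4\le C_\eps\,p_n^\eps\,\|\phi\|_2^4.$$
\end{lemma}

\noindent{\bf Proof.} At the cost of a numerical factor, we may assume that $a=\hat\phi$ is non-negative and even, with $\|a\|_2=1$. Let $Z=\int\phi^4\ge1$, and let $M=Cp_n^2\ge1$ be the constant in \eqref{rudin}. Put $k=\lceil C_0M^4\rceil$, where $C_0$ is a large absolute constant, and $N=100k^4$. As $N\le Cp_n^{32}$, it is enough to prove that $Z\le C_\eps N^\eps$ for every $\eps>0$.

For $U\subseteq F$, let $\phi_U=\sum_{\lambda\in U}a_\lambda e_\lambda$. By \eqref{rudin} and Lemma~\ref{linear},
\begin{equation}\label{small}
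\|\phi_U\|_4^4\le C_\eps N^\eps\qquad\text{if }|U|\le N^3.
\end{equation}
Give each $(\lambda_1,\dots,\lambda_4)\in F^4$ with sum $0$ the probability $a_{\lambda_1}\cdots a_{\lambda_4}/Z$. This law is invariant under permutations. Let $B$ and $\Delta$ be the sets of values taken with probability more than $1/N$ by $\lambda_1$ and by $\lambda_1+\lambda_2$ respectively. Each has at most $N$ elements. Call a quadruple \emph{generic} if no $\lambda_i$ is in $B$ and no $\lambda_i+\lambda_j$, $i\ne j$, is in $\Delta$.
\smallskip

1) \emph{Generic quadruples have probability less than $1/2$.} Suppose not, and condition on being generic. The sum of any one, two or three coordinates then takes each value with probability at most $2/N$. Concatenate $k$ independent generic quadruples. A set of four positions which is not one of the $k$ blocks meets some block in a proper non-empty subset, so its sum vanishes with probability at most $2/N$. Since $\binom{4k}4\cdot2/N\le1/2$, the blocks are, with probability at least $1/2$, the only sets of four positions with sum $0$.

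Give to $(\lambda_i)\in F^{4k}$ the weight $\prod a_{\lambda_i}$. For each partition of the positions into sets of size four, consider the tuples whose zero-sum sets of size four are exactly the parts of this partition. We have shown that they have total weight at least $\frac12(Z/2)^k$. Different partitions give disjoint families of tuples. Therefore
$$(M\sqrt{4k})^{4k}\ge\int\phi^{4k}\ge\frac{(4k)!}{k!\,24^k}\cdot\frac12\Big(\frac Z2\Big)^k\ge(c_1k^3)^k,$$
where $c_1>0$ is absolute. So $c_1k\le16M^4$, which is false if $C_0>16/c_1$.

It follows that one of the events $\{\lambda_1\in B\}$ and $\{\lambda_1+\lambda_2\in\Delta\}$ has probability at least $1/20$.
\smallskip

2) In the first case, $Z/20\le\int\phi_B\phi^3\le\|\phi_B\|_4Z^{3/4}$, and \eqref{small} gives the result.
\smallskip

3) In the second case,
\begin{equation}\label{popular}
Z/20\le\sum_{\delta\in\Delta}(a*a)(\delta)^2.
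\end{equation}
Let $r=|\Delta|$. By Lemma~\ref{linear}, there is a positive integer $t\le C_\eps N^\eps$ such that $\Lambda\cup(-\Lambda)$ has fewer than $tr$ points in $[D]$ for every $D\in\Gamma^{2r}$. Say that $\lambda,\lambda'\in F$, possibly equal, are \emph{neighbours} if $\lambda+\lambda'\in\Delta$. Each point has at most $r$ neighbours. Delete from $F$, one at a time and as long as possible, a point which has fewer than $t$ neighbours among the points still present. Let $U$ be the set which remains.

We claim that $|U|<r^3$. A point shares a neighbour with at most $r^2$ points. So, if $|U|\ge r^3$, we can choose $u_1,\dots,u_r\in U$ with pairwise disjoint sets of neighbours. Together these sets contain at least $tr$ points, all of the form $\delta-u_i$ with $\delta\in\Delta$. This contradicts the choice of $t$.

For a deleted point $\lambda$, let $\Delta_\lambda$ be the set of $\delta\in\Delta$ such that $\delta-\lambda$ was present just before the deletion of $\lambda$. Then $|\Delta_\lambda|<t$. With $a'=a\ind_U$, we have, for $\delta\in\Delta$,
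\begin{align*}
(a*a)(\delta)&\le(a'*a')(\delta)+2\sum_{\lambda\,:\,\delta\in\Delta_\lambda}a_\lambda a_{\delta-\lambda}\\
&\le(a'*a')(\delta)+2\Big(\sum_{\lambda\,:\,\delta\in\Delta_\lambda}a_\lambda^2\Big)^{1/2}.
\end{align*}
So \eqref{popular} gives $Z/20\le2\|\phi_U\|_4^4+8t$, and \eqref{small} completes the proof.\qed

\noindent{\bf Proof of Theorem~\ref{main}.} Let $n\ge2$, let $E\subseteq\Lambda$ be non-empty with $|E|\le n$, and take $g$ as in \eqref{local}. Its spectrum lies in a symmetric subset of $\Lambda\cup(-\Lambda)$ with at most $2n^b\le n^{b+1}$ elements. By \eqref{holder} and Lemma~\ref{four},
$$p(E)^2/9\le\|g\|_2^2\le\|g\|_4^4/\|g\|_2^4\le C_\eps\,(p_{n^{b+1}})^\eps.$$
Take $\eps=1/(2b+2)$. Then $\log p_n\le C+\eps\log p_{n^{b+1}}$ for all $n\ge2$. Iterating $j$ times, and using $p_N\le N$ at the last step, we get
$$\log p_n\le2C+\eps^j(b+1)^j\log n=2C+2^{-j}\log n.$$
Letting $j\to\infty$, we see that $p_n$ is bounded by a constant depending only on $K$. By \eqref{one}, the Sidon constant of $\Lambda$ is at most $K\sup_np_n^2$.\qed

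\section{Unconditional bases}

\begin{theorem}\label{basis}
Let $G$ be a compact connected abelian group and $\Lambda\subseteq\Gamma$. If $\CC_\Lambda$ is isomorphic to a complemented subspace of a Banach space with an unconditional basis, then $\Lambda$ is a Sidon set. In particular, for $\Lambda\subseteq\Z$, the space $\CC_\Lambda(\T)$ has an unconditional basis if and only if $\Lambda$ is a Sidon set.
\end{theorem}

\noindent{\bf Proof.} The space $\CC_\Lambda$ has the Gordon--Lewis property. By Theorem~\ref{main}, it suffices to show that $\Lambda$ is nowhere syndetic. The hypothesis passes to traces, so suppose that $\Lambda\subseteq\Z$ has bounded gaps. Finitely many translates of $\Lambda$ cover $\N$. By Hindman's theorem \cite{H}, one of them contains all the sums of distinct terms of some infinite increasing sequence. Hence $\Lambda\supseteq A+B$ for two infinite sets $A,B$. This is ruled out by the theorem of Neuwirth and Ricard (\cite{NR}, Theorem 7.4). We include a proof in our setting.

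There are operators $T_i$ of rank at most one on $\CC_\Lambda$ such that $f=\sum_iT_if$ unconditionally for every $f$. Put $\phi_i(\lambda)=\hat{T_ie_\lambda}(\lambda)$. For each $\lambda\in\Lambda$, the series $\sum_i\phi_i(\lambda)$ converges absolutely to $1$. For each $i$, $\phi_i(\lambda)\to0$ as $|\lambda|\to\infty$.

Choose $a_1\in A$, $b_1\in B$, $a_2\in A$, $b_2\in B,\dots$ in this order, attaching consecutive finite intervals of indices $i$ to the successive choices. Each choice creates finitely many new sums $a_k+b_l$. Take the new element so large that, at each new sum, the earlier intervals contribute less than $1/10$ to $\sum_i|\phi_i|$. Then take the new interval so long that the later indices also contribute less than $1/10$.

Let $I$ be the union of the intervals attached to the $b_l$. The operator $T=\sum_{i\in I}T_i$ is bounded, and $\psi=\sum_{i\in I}\phi_i$ satisfies
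\begin{equation}\label{triangle}
|\psi(a_k+b_l)-1|\le1/5\quad(k\le l),\qquad|\psi(a_k+b_l)|\le1/5\quad(k>l).
\end{equation}
The bounded functional $f\mapsto\int_\T(Tf_t)(-t)\,dt$ takes the value $\psi(\lambda)$ at $e_\lambda$. By the Hahn--Banach theorem, there is a measure $\mu$ such that $\psi(a_k+b_l)=\int e_{a_k}e_{b_l}\,d\mu$. Pass to subsequences along which $(e_{a_k})$ and $(e_{b_l})$ converge weakly in $L^2(|\mu|)$. The two iterated limits of $\psi(a_k+b_l)$ then exist and are equal, which contradicts \eqref{triangle}.\qed

\noindent{\bf Remark 1.} Connectedness cannot be dropped from Theorems~\ref{main} and~\ref{basis}. In $G=\prod_n\{-1,1\}^n$, let $\Lambda$ be the set of non-trivial characters which depend on one factor only. Then $\CC_\Lambda$ is isomorphic to $\big(\bigoplus_n\ell_\infty^{2^n-1}\big)_{\ell_1}$. This space has an unconditional basis, but it is not isomorphic to $\ell_1$.
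\medskip

\noindent{\bf Remark 2.} The compactness argument of Section 3 gives no value for $S(K)$. This function grows at least exponentially. Indeed, $\{0,\dots,N\}$ has Sidon constant of order $\sqrt N$, while the Dirichlet projection shows that its span has Gordon--Lewis constant $O(\log N)$.
\medskip

\noindent{\bf Question.} Does Theorem~\ref{main} hold with $\log S(K)$ bounded by a polynomial in $K$?

\end{document}
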